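# Derivation of the viscoelastic stress for moving and hydrodynamically interacting Brownian rigid particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $n$ axisymmetric rigid Brownian particles of size $r$ in a Stokes flow. They translate and rotate according to the exact many-body mobility matrix, with noise given by the fluctuation–dissipation relation. If they start at least $\Lambda r\sqrt{\log n}$ apart, we derive the Fokker–Planck equation of the Doi model and, to first order in the volume fraction $\phi_n$, both its viscous and its elastic stress. Thermal fluctuations of the fluid are negligible at this order if $n\phi_n\to\infty$, and this condition is sharp.

Höfer, Leocata and Mecherbet obtained the elastic stress for fixed centers and independent orientations, assuming $\phi_n\log n\to0$ and distances at least of order $n^{-1/3}$. For fixed centers we remove the logarithm, replace the separation by a mild condition, and allow the orientations to interact.

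## 1 Introduction

A dilute suspension of axisymmetric Brownian particles is commonly described by the Doi model [DE]. Without inertia and spatial diffusion it reads

$$
\begin{cases}
\partial_tf+u\cdot\nabla_xf+\operatorname{div}_\xi\big((J(\xi)\nabla u+\mathrm{De}^{-1}P_{\xi^\perp}h)f\big)=\mathrm{De}^{-1}\Delta_\xi f,\\
-\Delta u+\nabla p=g+\phi\operatorname{div}\big(\sigma_v+\mathrm{De}^{-1}(\sigma_e+\sigma_h)\big),\qquad\operatorname{div}u=0 .
\end{cases}\tag{1.1}
$$

Here $f(t,x,\xi)$ is the density of particles with position $x\in\mathbb R^3$ and orientation $\xi\in\mathbb S^2$, $\phi$ is the volume fraction and $\mathrm{De}$ the Deborah number. The data $g$ and $h$ describe an external force and an external torque, and $J(\xi)\nabla u$ is Jeffery's rotation. The viscous stress, the elastic stress and the stress due to the torque are

$$
\sigma_v=\int\mathbb C(\xi)\nabla u\,f\,d\xi,\qquad
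\sigma_e=\gamma\beta\int(3\xi\otimes\xi-\mathrm{Id})f\,d\xi,\qquad
\sigma_h:A=-\gamma\int h\cdot J(\xi)A\,f\,d\xi ,
$$

where $A$ is any traceless matrix. The coefficients $J,\mathbb C,\gamma,\beta$ depend only on the particle shape. We justify (1.1), to first order in $\phi$, from the microscopic dynamics.

### 1.1 Previous mathematical results

The closest work is that of Höfer, Leocata and Mecherbet [HLM], who gave the first rigorous derivation of $\sigma_e$. They fix the particle centers, let the orientations diffuse independently, and assume

$$
\phi_n\log n\to0,\qquad \min_{i\ne j}|x_i-x_j|\ge cn^{-1/3}.\tag{1.2}
$$

Among the open problems they list are the inclusion of translations, the hydrodynamic coupling of the orientations, and the removal of the logarithm.

For non-Brownian particles in a given configuration, $\sigma_v$ was derived in [NS, HW] and, under mild separation conditions, in [GVH1]. Dynamical results for sedimenting spheres are in [Höf, Mec, HS]. Duerinckx [Due] derived a Doi-type model for well-separated non-Brownian particles with $\phi_n\log n$ small, and records the Brownian case with translational diffusion as an open problem. By [HMS], no mean-field description of the individual orientations can be expected at the next order in $\phi$; see also [GVH2].

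### 1.2 Heuristics

Test the fluid velocity against a force $\psi$. By reciprocity, the Brownian contribution is the thermal energy times the divergence, in configuration space, of the particle velocities that $\psi$ would produce. This is the formula for the Brownian stress of Batchelor [Bat] and Bossis and Brady [BB]. For one particle the divergence equals $-3\beta\,\xi\cdot\nabla v\,\xi$, where $v$ is the flow driven by $\psi$. This gives $\sigma_e$.

Only the *trace* of the shape derivative enters. We show that each diagonal entry is determined by the flow next to a single particle, so that energy estimates suffice and no logarithm appears.

When the centers move, the largest Brownian displacement during one rotational relaxation time is of order $r\sqrt{\log n}$. Particles that start further apart should therefore never meet. The random forces also produce a macroscopic velocity of size at most $r^{3/2}$, which competes with the signal $\phi_n$. The ratio of the two is $(n\phi_n)^{-1/2}$.

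### 1.3 Formal statement of the main results

Let $u^0$ be the Stokes flow driven by $g$. We prove

$$
u_n=u^0+\frac{\phi_n}{\mathrm{De}}\,\big(u+o(1)\big),
$$

where $u$ is the Stokes flow driven by the stresses in (1.1), and we prove that the empirical measure converges to $f$. We treat $\mathrm{De}=1$ and $\mathrm{De}\to0$.

* **Fixed centers (Theorem 3.1).** Condition (1.2) is replaced by a uniform non-overlap condition and the requirement that most particles have no neighbor within a bounded number of radii. The result covers the model of [HLM] and the model with fully coupled rotations.
* **The full model (Theorem 3.2).** The particles translate, rotate and interact. For $\mathrm{De}=1$ the only geometric condition is an initial distance $\Lambda r\sqrt{\log n}$. For particles separated as in (1.2), it holds whenever $\phi_n(\log n)^{3/2}\to0$.
* **The threshold (Theorem 3.3).** For the full model with $\mathrm{De}=1$ and such particles, the expansion holds if and only if $n\phi_n\to\infty$.

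### 1.4 Organization of the paper

Section 2 describes the models and Section 3 states the results. Section 4 contains all estimates for the Stokes equations. Section 5 shows that moving particles stay apart, and Section 6 passes to the limit.

## 2 The microscopic model

### 2.1 The particles

The reference particle $\mathcal B\subset\overline{B(0,1)}$ is the closure of a smooth connected domain and is invariant under rotations about $e_3$. A configuration $Z=(x_i,\xi_i)_{i\le n}$ determines the particles $\mathcal B_i=x_i+rR_i\mathcal B$, where $R_i\in SO(3)$ and $R_ie_3=\xi_i$. We set

$$
\phi_n=nr^3,\qquad d_i=\min_{j\ne i}|x_i-x_j|,\qquad d_{\min}=\min_id_i ,
$$

and only consider configurations with $d_{\min}>2r$.

### 2.2 The mobility matrix

Let $\mathcal V$ be the space of divergence-free fields in $\dot H^1(\mathbb R^3)$, with scalar product

$$
a(u,w)=r^{-3}\int\nabla u:\nabla w .
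$$

Let $\mathcal V_Z$ be the subspace of fields that are rigid on each particle, that is, $w=V_i(w)+\omega_i(w)\times(x-x_i)$ on $\mathcal B_i$. Let $P_Z$ be the orthogonal projection onto $\mathcal V_Z$, and put

$$
\Pi w=\big(V_i(w)/r,\ \omega_i(w)\big)_{i\le n}\in\mathbb R^{6n}.
$$

Components are indexed by $I=(i,\alpha)$ with $1\le\alpha\le6$. The superscripts $\mathrm{tr}$ and $\mathrm{rot}$ select $\alpha\le3$ and $\alpha\ge4$. We call $F\in\mathbb R^{6n}$ a *torque vector* if $F^{\rm tr}=0$.

For a force density $\psi$, let $v_\psi$ solve $-\Delta v_\psi+\nabla p=\psi$, $\operatorname{div}v_\psi=0$ in $\mathbb R^3$. For $v\in\mathcal V$ and $F\in\mathbb R^{6n}$, define $u=u_Z[v,F]\in\mathcal V_Z$ by

$$
a(u,w)=a(v,w)+F\cdot\Pi w\qquad\text{for all }w\in\mathcal V_Z.\tag{2.1}
$$

For $v=v_g$, this is the weak form of the Stokes problem with no-slip conditions, force density $g$, and additional forces $r^2F_i^{\rm tr}$ and torques $r^3F_i^{\rm rot}$ on the particles. We write

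$$
\Pi u_Z[v,F]=b[v]+MF .
$$

The mobility matrix $M=M(Z)$ is symmetric. It is positive definite because $\Pi$ is onto. From (2.1),

$$
a(u_Z[0,F],v)=F\cdot b[v],\qquad U\cdot M^{-1}U=\min\{a(w,w):w\in\mathcal V_Z,\ \Pi w=U\}.\tag{2.2}
$$

Consider now one force-free particle, and let $\nabla v=A$ be constant near it. By symmetry [Jef, Bre], its angular velocity is $\Omega(\xi)A+m(\xi)F^{\rm rot}$, with

$$
\Omega(\xi)A=\tfrac12\operatorname{curl}(Ax)+\beta\,\xi\times A^{\rm sym}\xi,\qquad m(\xi)=\gamma^{-1}P_{\xi^\perp}+\gamma_\parallel^{-1}\xi\otimes\xi ,
$$

for some $\beta\in\mathbb R$ and $\gamma,\gamma_\parallel>0$. Its translational velocity relative to $v$ does not depend on its position. If $w_A$ is the disturbance $u-v$ for $F=0$, we set

$$
A':\mathbb C(\xi)A=a(w_A,w_{A'}),\qquad J(\xi)A=(\Omega(\xi)A)\times\xi .
$$

In the notation of [HLM], where translation and rotation decouple, $m^{-1}=\mathcal R_2$, $\gamma=\gamma_{rot}$ and $\gamma\beta=\gamma_E$.

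Let $\mathcal R_k=(e_k\times\xi)\cdot\nabla_\xi$. For scalar functions $\varphi$ and traceless $A$, direct computation gives

$$
\mathcal R\cdot\mathcal R\varphi=\Delta_\xi\varphi,\qquad\mathcal R\cdot(\varphi\,\xi)=0,\qquad\mathcal R\cdot(\Omega(\xi)A)=-3\beta\,\xi\cdot A\xi.\tag{2.3}
$$

On configuration space we use the derivatives $\partial_{(i,k)}=r\,\partial/\partial x_i^k$ and $\partial_{(i,3+k)}=\mathcal R_k$ acting on $\xi_i$, for $k=1,2,3$. We write $\operatorname{div}\theta=\sum_I\partial_I\theta_I$ and $(\operatorname{div}M)_{I'}=\sum_I\partial_IM_{II'}$.

### 2.3 The dynamics

We take the thermal energy to be $\kappa r^3$ with $\kappa=\gamma/\mathrm{De}$, so that an isolated particle has rotational diffusivity $1/\mathrm{De}$. Let $u^0=v_g$ and $F^h_i=(0,\kappa\,\xi_i\times h(t,x_i,\xi_i))$. The **full model (F)** is

$$
\begin{aligned}
dx_i&=r\,dY_i^{\rm tr},\qquad d\xi_i=\circ\,dY_i^{\rm rot}\times\xi_i,\\
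dY&=\big(b[u^0]+MF^h+\kappa\operatorname{div}M\big)\,dt+\sqrt{2\kappa M}\,dB,
\end{aligned}\tag{2.4}
$$

where $B$ is a Brownian motion in $\mathbb R^{6n}$.

This is the usual Stokesian Brownian dynamics [EM]. The drift $\kappa\operatorname{div}M$ gives the thermal motion the Smoluchowski generator $\kappa\operatorname{div}(M\partial\,\cdot)$. It is the standard way to read the fluctuation–dissipation relation in [HLM, Section 2.3]; a literal Stratonovich reading would depend on the choice of the square root.

For smooth $\theta(t,Z)\in\mathbb R^{6n}$, the Itô–Stratonovich conversion gives

$$
\theta\cdot\circ\,dY=\big(\theta\cdot(b[u^0]+MF^h)+\kappa\operatorname{div}(M\theta)\big)dt+\theta\cdot\sqrt{2\kappa M}\,dB.\tag{2.5}
$$

The fluid velocity is the Stokes flow with force density $g$ and particle velocities $\dot Y$:

$$
u_n=u_Z\big[u^0,M^{-1}(\dot Y-b[u^0])\big].\tag{2.6}
$$

### 2.4 Simplifications of the model

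In both simplified models the centers are fixed, the particles are force-free and $g=0$. The operator $\operatorname{div}$ then involves only rotational indices.

**Coupled rotations (R).** We restrict (2.4)–(2.6) to the rotational indices. Thus $M$ is replaced by its rotational block $M^{\rm rot}$.

**Decoupled rotations (D).** Here

$$
\begin{aligned}
d\xi_i&=\sqrt{2/\mathrm{De}}\circ dB_i\times\xi_i+\mathrm{De}^{-1}P_{\xi_i^\perp}h\,dt,\\
u_n&=u_Z[0,F],\qquad F_i=\big(0,\sqrt{2\kappa\, m(\xi_i)^{-1}}\circ\dot B_i\big).
\end{aligned}
$$

For $\mathrm{De}=1$ and $\mathrm{De}=\phi_n$, these are the two systems of [HLM]. Our sign convention makes a particle turn in the sense of the applied torque; the opposite convention only changes the sign of $u_n$. In (D) the external torque does not act on the fluid.

## 3 Main results

### 3.1 Assumptions

Fix $T>0$ and $s\in(\frac12,1)$. Let $g\in C_c^\infty([0,T]\times\mathbb R^3)$, and let $h$ be smooth and bounded with all its derivatives. Either $\mathrm{De}=1$ for all $n$, or $1\ge\mathrm{De}\to0$. We denote the limit by $\mathrm{De}_*$.

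Let $S_n(t)=\frac1n\sum_i\delta_{(x_i(t),\xi_i(t))}$ and $x_i^0=x_i(0)$. We always assume

$$
\sup_n\max_i|x_i^0|<\infty,\qquad S_n(0)\rightharpoonup f_0\ \text{ for some probability measure }f_0.\tag{A0}
$$

The initial data are deterministic. Random data independent of $B$ are covered by conditioning.

For fixed centers we assume that, for some $\lambda>1$,

$$
d_{\min}\ge2\lambda r,\qquad\varepsilon(Z):=\Big(\frac1n\sum_i\frac r{d_i}\Big)^{1/2}\longrightarrow0.\tag{A1}
$$

The second condition says that, for every $L$, the fraction of particles with a neighbor within distance $Lr$ tends to zero. These conditions are of the type introduced in [GVH1]. If $d_{\min}\ge cn^{-1/3}$, they hold as soon as $\phi_n\to0$.

For the full model we assume instead

$$
d_{\min}(0)\ge\Lambda\,r\,\ell_n,\qquad\ell_n:=\sqrt{\log n}/\mathrm{De}.\tag{A2}
$$

In both cases (A0) gives $r\le d_{\min}(0)\le Cn^{-1/3}$.

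### 3.2 Notion of solution

By Lemma 4.4 below, $M$ and $b[v]$ are smooth on $\{d_{\min}>2r\}$ when $v$ is smooth. Hence (R) and (D) have unique global solutions, and (F) has a unique solution for as long as it stays in that set.

Following [HLM], we define the fluid velocity as the time derivative of a Stratonovich integral. Since $\langle w,\psi\rangle=r^3a(w,v_\psi)$ for $w\in\mathcal V$, formulas (2.2) and (2.6) lead to $u_n:=u^0+\partial_tU_n$, where

$$
\langle U_n(t),\psi\rangle=r^3\int_0^ta(P_Zu^0-u^0,v_\psi)\,dt'+r^3\int_0^tM^{-1}b[v_\psi]\cdot\big(\circ\,dY-b[u^0]\,dt'\big)\tag{3.1}
$$

for $\psi\in C_c^\infty(\mathbb R^3;\mathbb R^3)$. In (D) the right-hand side is replaced by

$$
r^3\sum_i\int_0^tb_i^{\rm rot}[v_\psi]\cdot\sqrt{2\kappa m(\xi_i)^{-1}}\circ dB_i ,
$$

which is the definition in [HLM]. We write $N_n$ for the martingale part of $\frac{\mathrm{De}}{\phi_n}U_n$.

For open $\mathcal O\subset\mathbb R^3$, let $H^s_0(\mathcal O)$ be the closure of $C_c^\infty(\mathcal O)$ in $H^s(\mathbb R^3)$, and $H^{-s}(\mathcal O)$ its dual. We use the space

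$$
\mathcal X(\mathcal O)=H^{-s}(0,T;H^{-s}(\mathcal O)).
$$

### 3.3 Convergence results

Let $X_t$ be the flow of $u^0$, and $\rho_0$ the spatial marginal of $f_0$.

If $\mathrm{De}=1$, let $f$ be the measure-valued solution of

$$
\partial_tf+u^0\cdot\nabla_xf+\operatorname{div}_\xi\big((J(\xi)\nabla u^0+P_{\xi^\perp}h)f\big)=\Delta_\xi f,\qquad f(0)=f_0 .
$$

If $\mathrm{De}\to0$, let $f(t)=((X_t)_\#\rho_0)(dx)\,\bar f_{t,x}(\xi)\,d\xi$, where $\bar f_{t,x}$ is the unique probability density with $\Delta_\xi\bar f=\operatorname{div}_\xi(P_{\xi^\perp}h\,\bar f)$.

We say that *$S_n$ converges to $f$* if the following holds in probability:

* for $\mathrm{De}=1$, $\ \sup_{t\le T}\mathcal W_1(S_n(t),f(t))\to0$;
* for $\mathrm{De}\to0$, $\ \int_0^T\langle S_n-f,\varphi\rangle\,dt\to0$ for every continuous $\varphi(t,x,\xi)$.

Finally, let $u$ solve

$$
-\Delta u+\nabla p=\operatorname{div}\big(\mathrm{De}_*\sigma_v+\sigma_e+\sigma_h\big),\qquad\operatorname{div}u=0,\tag{3.2}
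$$

where the stresses are evaluated at $(u^0,f)$. In (R) and (D) we have $\sigma_v=0$, and in (D) the term $\sigma_h$ is omitted.

**Theorem 3.1.** *Assume (A0) and (A1). In each of the models (D) and (R), $S_n$ converges to $f$, and*

$$
\frac{\mathrm{De}}{\phi_n}\,u_n\to u\quad\text{in probability in }\mathcal X(\mathbb R^3).
$$

For (D) this gives the limits of [HLM, Section 3.3], with the same topology for the velocity, without (1.2) and without independence of the initial orientations.

**Theorem 3.2.** *There are $\Lambda,c>0$, depending only on $\mathcal B,g,h,T$, such that the following holds for (F) under (A0) and (A2).*

1. *With probability tending to one, the solution exists on $[0,T]$ and satisfies $|x_i(t)-x_j(t)|\ge c|x_i^0-x_j^0|$ for all $i,j,t$.*
2. *$S_n$ converges to $f$.*
3. *For every ball $\mathcal O$, $\ \frac{\mathrm{De}}{\phi_n}(u_n-u^0)-\partial_tN_n\to u$ in probability in $\mathcal X(\mathcal O)$.*
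4. *If moreover $n\phi_n/\mathrm{De}\to\infty$, then for every ball $\mathcal O$,*
$$
\frac{\mathrm{De}}{\phi_n}(u_n-u^0)\to u\quad\text{in probability in }\mathcal X(\mathcal O).\tag{3.3}
$$

**Theorem 3.3.** *In the setting of Theorem 3.2, let $\mathrm{De}=1$ and $d_{\min}(0)\ge c_0n^{-1/3}$ for some $c_0>0$. Then (3.3) holds for every ball $\mathcal O$ if and only if $n\phi_n\to\infty$.*

### 3.4 Limitations

One would like Theorem 3.2 to hold under (A1) in place of (A2). We do not prove this. Without (A2), close encounters must be expected, and our estimates degenerate as the gap between two particles closes.

For moving particles, we therefore do not cover the part $\phi_n\gg(\log n)^{-3/2}$ of the range (1.2). Nor do we cover $\mathrm{De}=\phi_n$, where the elastic stress acts back on the particles at order one. Neither restriction is present in Theorem 3.1.

## 4 Approximation of the solution operator

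In this section $d_{\min}\ge2\lambda r$. Constants may depend on $\mathcal B,\lambda,s$, but not on $n$, $r$ or $Z$. Set $q=6/(3-2s)>3$ and

$$
\|v\|_*=\|\nabla v\|_{L^\infty}+\|\nabla^2v\|_{L^q}.
$$

The Calderón–Zygmund, Sobolev and Morrey inequalities give

$$
\|v_\psi\|_*+\|\nabla v_\psi\|_{C^{0,s-1/2}}\le C\|\psi\|_{H^s}.\tag{4.1}
$$

The following proposition contains what we need to identify the limit.

**Proposition 4.1.** *Let $v,v'\in\mathcal V$ be smooth with $\|v\|_*,\|v'\|_*\le1$, and let $F$ be a torque vector with $|F_j|\le1$ for all $j$. Put $u=u_Z[v,F]$, $A_j=\nabla v(x_j)$ and $\eta=\varepsilon(Z)+r^{s-1/2}$. Then*

$$
\frac1n\sum_j\Big(\big|\omega_j(u)-\Omega(\xi_j)A_j-m(\xi_j)F_j^{\rm rot}\big|+\big|M^{\rm rot}_{jj}-m(\xi_j)\big|\Big)\le C\eta,\tag{4.2}
$$

$$
\Big|\frac1n\operatorname{div}\Pi u+\frac{3\beta}n\sum_j\xi_j\cdot A_j\xi_j\Big|\le C\eta,\tag{4.3}
$$

$$
\Big|\frac1na(P_Zv-v,v')+\frac1n\sum_j\nabla v'(x_j):\mathbb C(\xi_j)A_j\Big|\le C\eta.\tag{4.4}
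$$

*In (4.3), $v$ and $F$ are held fixed, and the divergence may be taken over all indices or over the rotational ones. Moreover, for all $v\in\mathcal V$,*

$$
M\ge c\,\mathrm{Id},\quad M^{\rm rot}\le C\,\mathrm{Id},\quad M_{II}\le C,\quad|b^{\rm rot}[v]|^2\le\frac C{r^3}\sum_j\int_{B(x_j,\lambda r)}|\nabla v|^2.\tag{4.5}
$$

The rescaling $w\mapsto r^{-1}w(r\,\cdot)$ preserves $a$, $\Pi$, $M$ and $\partial_I$. **In the proofs of this section we therefore take $r=1$.** The hypothesis on $v$ becomes $\|\nabla v\|_{L^\infty}\le1$ and $\|\nabla^2v\|_{L^q}\le\delta$, where $\delta$ denotes the original value of $r^{s-1/2}$.

### 4.1 Superposition of single-particle flows

Fix $\mu\in(1,\lambda)$. The balls $K_j=B(x_j,\mu)$ are disjoint. We write $\|w\|=\|\nabla w\|_{L^2(\mathbb R^3)}$ and $\|w\|_j=\|\nabla w\|_{L^2(K_j)}$, and we let $(w)_j$ be the mean of $w$ on $K_j$.

A cutoff, Poincaré's inequality and the Bogovskii operator on an annulus give a linear map $E_j:\mathcal V\to\mathcal V\cap H^1_0(K_j)$ with

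$$
E_jw=w-(w)_j\ \text{ on }B(x_j,1),\qquad\|E_jw\|\le C\|w\|_j .
$$

For $\Sigma\in L^2$, define $\mathcal K\Sigma\in\mathcal V$ by $a(\mathcal K\Sigma,w)=\int\Sigma:\nabla w$. If $\Sigma$ is supported in $\overline{K_j}$ and $\|\Sigma\|_{L^2}\le\varsigma$, we call $\mathcal K\Sigma$ a *dipole at $x_j$ of strength at most $\varsigma$*. By Riesz' theorem, every linear functional on $\mathcal V$ bounded by $\varsigma\|w\|_j$ is represented by such a dipole. Since $\mathcal K$ is the convolution with the gradient of the Oseen tensor,

$$
\|\mathcal K\Sigma\|\le\varsigma,\qquad|\nabla^k\mathcal K\Sigma(x)|\le C\varsigma|x-x_j|^{-2-k}\quad(k=0,1,\ \ |x-x_j|\ge\lambda).\tag{4.6}
$$

Let $u^j[v,F_j]$ be the solution of (2.1) when only particle $j$ is present. For $I=(j,\alpha)$ put $p_I=u_Z[0,e_I]$ and $p_I^j=u^j[0,e_\alpha]$.

**Lemma 4.2.** *Let $v\in\mathcal V$, let $F$ be a torque vector, and put $\varsigma_j=\|v\|_j+|F_j|$.*

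1. *$\|u_Z[v,F]-v\|^2\le C\sum_j\varsigma_j^2$.*
2. *$w_j:=u^j[v,F_j]-v$ is a dipole at $x_j$ of strength at most $C\varsigma_j$.*
3. *$\|p_I\|\le\|p_I^j\|\le C$ and $\|p_I-p_I^j\|^2\le C/d_j$.*

*Proof.* Let $w=u_Z[v,F]-v$ and $e=\sum_jE_jv$. Then $w+e\in\mathcal V_Z$, and $|\omega_j(\zeta)|\le C\|\zeta\|_j$ for $\zeta\in\mathcal V_Z$. Testing (2.1) with $w+e$ gives

$$
\|w\|^2\le\|w\|\|e\|+C|F|(\|w\|+\|e\|),
$$

which proves 1. The case of one particle gives $\|w_j\|\le C\varsigma_j$.

For any $\zeta\in\mathcal V$, the field $\zeta-E_j\zeta$ is constant on $\mathcal B_j$, so the torque does no work on it. Hence $a(w_j,\zeta)=a(w_j,E_j\zeta)$, which proves 2.

By Sobolev's inequality, $\|p^j_I\|^2=\Pi_Ip_I^j\le C\|p_I^j\|$. Furthermore,

$$
a(p_I^j,\zeta)=a(p_I^j,E_j\zeta)+e_\alpha\cdot((\zeta)_j,0).
$$

So $p_I^j$ is a dipole plus the flow of a uniform force on $K_j$, and $|\nabla p_I^j|\le C|x-x_j|^{-2}$ for $|x-x_j|\ge\lambda$. Now $p_I=P_Zp_I^j$ and $p_I^j-\sum_{i\ne j}E_ip_I^j\in\mathcal V_Z$. Therefore

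$$
\|p_I-p_I^j\|^2\le C\sum_{i\ne j}\|p_I^j\|_i^2\le C\int_{|x-x_j|\ge d_j/2}|x-x_j|^{-4}\,dx\le C/d_j.\qquad\square
$$

The next lemma controls the interactions in $\ell^2$, without any logarithm. We smear each dipole over the empty ball around its particle. This device is familiar from Coulomb systems; compare [GVHi] for suspensions.

**Lemma 4.3.** *In the setting of Lemma 4.2, suppose that $\varsigma_j\le C$ for all $j$, and let $u=u_Z[v,F]$. Then*

$$
\Big\|u-v-\sum_jw_j\Big\|^2+\sum_j\|u-v-w_j\|_j^2\le C\sum_jd_j^{-3}\le Cn\,\varepsilon(Z)^2 .
$$

*Proof.* Write $w_j=\mathcal K\Sigma_j$. Choose a radial $\varrho\in C_c^\infty(B(0,1))$ with $\int\varrho=1$ and $\int|y|^2\varrho=0$. Put

$$
l_j=d_j/2-\mu\ge c\,d_j,\qquad\tilde\Sigma_j=\Sigma_j*\big(l_j^{-3}\varrho(\cdot/l_j)\big),\qquad\tilde w_j=\mathcal K\tilde\Sigma_j .
$$

The $\tilde\Sigma_j$ are supported in the disjoint balls $B(x_j,d_j/2)$. By Young's inequality, $\|\tilde\Sigma_j\|_{L^2}^2\le Cd_j^{-3}$.

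Outside $\overline{K_j}$, $w_j$ is biharmonic. The mean of a biharmonic function $w$ over a sphere of radius $l$ about $x$ is $w(x)+\frac{l^2}6\Delta w(x)$. By the choice of $\varrho$, it follows that $\tilde w_j=w_j$ outside $B(x_j,d_j/2)$, and in particular on $K_i$ for $i\ne j$.

Set $z_i=\sum_{j\ne i}w_j$. On $K_i$ we have $z_i=\sum_j\tilde w_j-\tilde w_i$, whence

$$
\sum_i\|z_i\|_i^2\le2\Big\|\sum_j\tilde w_j\Big\|^2+2\sum_i\|\tilde w_i\|^2\le4\sum_j\|\tilde\Sigma_j\|_{L^2}^2\le C\sum_jd_j^{-3}.
$$

Let $\bar u=v+\sum_jw_j$. By (2.1), $u=P_Z\bar u$. Since $\bar u-\sum_iE_iz_i\in\mathcal V_Z$, we get $\|u-\bar u\|^2\le C\sum_i\|z_i\|_i^2$. Finally, $u-v-w_i=(u-\bar u)+z_i$. $\square$

### 4.2 Shape derivatives

For $I=(j,\alpha)$, choose a divergence-free $\chi_I\in C_c^\infty(K_j)$ that equals, near $\overline{B(x_j,1)}$, the constant $e_k$ if $\alpha=k\le3$, and $e_k\times(x-x_j)$ if $\alpha=3+k$. We take these fields to be translates of six fixed ones. Define

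$$
\begin{aligned}
\mathfrak b_I(u,w)&=\int_{K_j}\big(\nabla(\nabla\chi_I\,u)-\nabla u\nabla\chi_I\big):\nabla w+\nabla u:\big(\nabla(\nabla\chi_I\,w)-\nabla w\nabla\chi_I\big),\\
\mathfrak c_I(v,w)&=-\int_{K_j}\Delta v\cdot(\nabla\chi_I\,w-\nabla w\,\chi_I).
\end{aligned}
$$

Let $Q_\alpha=0$ for $\alpha\le3$, and $Q_{3+k}(V,\omega)=(e_k\times V,e_k\times\omega)$. We differentiate by transporting the weak formulation, as is classical in shape calculus [Sim].

**Lemma 4.4.** *Let $v\in\mathcal V$ be smooth and $F\in\mathbb R^{6n}$. Then $\Pi u_Z[v,F]$ is a smooth function of $Z$. For $u=u_Z[v,F]$ and $I=(j,\alpha)$,*

$$
\partial_I\Pi_Iu=-\mathfrak b_I\big(u-(u)_j,p_I\big)+\mathfrak c_I(v,p_I)+F_j\cdot Q_\alpha\Pi_jp_I.\tag{4.7}
$$

*The right-hand side is bilinear in $(u,v,F_j)$ and $p_I$. As such a form, it is bounded by*

$$
C\big(\|u\|_j+\|\nabla^2v\|_{L^2(K_j)}+|F_j|\big)\|p_I\|.\tag{4.8}
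$$

*Proof.* Let $\Theta_t$ be the flow of $\chi_I$. It preserves volume, and for small $t$ it moves particle $j$ rigidly in the direction $\partial_I$, leading to a configuration $Z_t$. The map

$$
w\mapsto\Theta_{t*}w=(\nabla\Theta_t\,w)\circ\Theta_t^{-1}
$$

is an isomorphism from $\mathcal V_Z$ to $\mathcal V_{Z_t}$. The pulled-back solution $u_t\in\mathcal V_Z$ solves $a_t(u_t,w)=L_t(w)$ for all $w\in\mathcal V_Z$, where

$$
a_t(u,w)=a(\Theta_{t*}u,\Theta_{t*}w),\qquad L_t(w)=a(v,w)-\int_{K_j}\Delta v\cdot(\Theta_{t*}w-w)+F\cdot\Pi\,\Theta_{t*}w .
$$

After the change of variables $x=\Theta_t(y)$, these are bounded forms that depend smoothly on $t$. The same holds for compositions of the $6n$ flows, which reach all nearby configurations. The Lax–Milgram theorem thus gives smoothness.

At $t=0$ we have

$$
\tfrac d{dt}\Pi_j\Theta_{t*}w=Q_\alpha\Pi_jw,\qquad\dot a=\mathfrak b_I,\qquad\dot L(w)=\mathfrak c_I(v,w)+F_j\cdot Q_\alpha\Pi_jw .
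$$

The $\alpha$-th component of $Q_\alpha U$ vanishes for every $U\in\mathbb R^6$. Hence

$$
\partial_I\Pi_Iu=\Pi_I\dot u=a(\dot u,p_I)=\dot L(p_I)-\mathfrak b_I(u,p_I).
$$

It remains to subtract the mean. For a constant vector $k_0$, the field $\nabla\chi_I\,k_0$ belongs to $\mathcal V_Z$. On $\mathcal B_j$ it vanishes if $\alpha\le3$, and it is constant if $\alpha\ge4$. In both cases

$$
\mathfrak b_I(k_0,p_I)=a(\nabla\chi_I\,k_0,p_I)=\Pi_I(\nabla\chi_I\,k_0)=0 .
$$

This proves (4.7). The bound (4.8) follows from Poincaré's inequality for $u$ and Sobolev's inequality for $p_I$. $\square$

### 4.3 Proof of Proposition 4.1

Choose a smooth $v^j\in\mathcal V$ equal to $A_j(x-x_j)$ near $\overline{K_j}$. By Morrey's inequality,

$$
\|v-v^j\|_j+\|\nabla^2(v-v^j)\|_{L^2(K_j)}\le C\delta .
$$

By Lemma 4.2, replacing $v$ by $v^j$ therefore changes $w_j$ by $O(\delta)$ in $\mathcal V$, and $\omega_j(u^j[v,F_j])$ by $O(\delta)$. By (4.8), it also changes $\partial_I\Pi_Iu^j[v,F_j]$ by $O(\delta)$.

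*Proof of (4.2).* We have $|\omega_j(u)-\omega_j(u^j[v,F_j])|\le C\|u-v-w_j\|_j$, and the average of this over $j$ is at most $C\varepsilon$ by Lemma 4.3. The angular velocity of $u^j[v^j,F_j]$ is $\Omega(\xi_j)A_j+m(\xi_j)F_j^{\rm rot}$. For the second term, use $M_{II'}=a(p_I,p_{I'})$ and Lemma 4.2(3).

*Proof of (4.3).* Apply (4.7) to $Z$ and to particle $j$ alone. The bilinear form is the same in both cases, so (4.8) gives

$$
\big|\partial_I\Pi_Iu-\partial_I\Pi_Iu^j[v,F_j]\big|\le C\|u-v-w_j\|_j+Cd_j^{-1/2}.
$$

The average over $j$ of the right-hand side is at most $C\varepsilon$. For $u^j[v^j,F_j]$, the translational part of the divergence is $\operatorname{tr}A_j=0$. By (2.3), the rotational part is $-3\beta\,\xi_j\cdot A_j\xi_j$.

*Proof of (4.4).* Take $F=0$, and let $w_j'$ be the single-particle disturbance of $v'$. The remainder $z=P_Zv-v-\sum_jw_j$ is orthogonal to $\mathcal V_Z$. By Lemma 4.3,

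$$
|a(z,v')|=\Big|a\Big(z,\sum_jE_jv'\Big)\Big|\le C\sqrt n\,\|z\|\le Cn\varepsilon .
$$

Since $v'+w_j'$ is rigid on $\mathcal B_j$,

$$
a(w_j,v')=-a(w_j,w_j')=-\nabla v'(x_j):\mathbb C(\xi_j)A_j+O(\delta).
$$

*Proof of (4.5).* Inserting $w=\sum_IU_I\chi_I$ in (2.2) gives $U\cdot M^{-1}U\le C|U|^2$. The other three bounds follow from Lemma 4.2(1) and (3), together with $F\cdot MF=\|u_Z[0,F]\|^2$. $\square$

### 4.4 Pointwise estimates through the method of reflections

For the full model we also need bounds on the drift

$$
\bar V_i=r\big(b[u^0]+MF^h+\kappa\operatorname{div}M\big)_i^{\rm tr}
$$

of each center. The key observation is that $\operatorname{div}M$ is, up to a bounded term, the response of the particles to one dipole per particle. This lets us proceed as in the deterministic works [Höf, Mec, HS, Due]. Here we take $\lambda=2$ and set

$$
\Gamma(Z)=\max_i\sum_{j\ne i}\frac{r^3}{|x_i-x_j|^3}.
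$$

**Lemma 4.5.** *There are $\Gamma_0>0$ and $C$, depending only on $\mathcal B,g,h$, such that if $d_{\min}\ge4r$ and $\Gamma(Z)\le\Gamma_0$, then*

$$
\begin{aligned}
|\bar V_i-u^0(x_i)|&\le\frac C{\mathrm{De}}\Big(r+\sum_{j\ne i}\frac{r^3}{|x_i-x_j|^2}\Big),\\
|\bar V_i-\bar V_k|&\le C|x_i-x_k|+\frac C{\mathrm{De}}\big(r+\Gamma(Z)\,|x_i-x_k|\big).
\end{aligned}
$$

*Proof.* We rescale to $r=1$, which preserves $\|\nabla u^0\|_{L^\infty}$.

*Step 1: the Brownian drift.* The functional

$$
w\mapsto-\sum_\alpha\mathfrak b_{(j,\alpha)}\big(w-(w)_j,p_{(j,\alpha)}\big)
$$

is bounded by $C\|w\|_j$. It is therefore represented by a dipole $y_j$ at $x_j$ of strength at most $C$.

Apply (4.7) with $v=0$ and $F=e_{I'}$, and sum over $I$. The last term in (4.7) contributes only for the particle to which $I'$ belongs. With (2.2) we obtain

$$
(\operatorname{div}M)_{I'}=a\Big(\sum_jy_j,p_{I'}\Big)+O(1)=b_{I'}\Big[\sum_jy_j\Big]+O(1).
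$$

Hence $\bar V_i=V_i(u)+O(1/\mathrm{De})$, where $u=u_Z[v,F^h]$ and $v=u^0+\kappa\sum_jy_j$. By (4.6), $\|v\|_j+|F^h_j|\le C/\mathrm{De}$.

*Step 2: decomposition into dipoles.* Define $w_j^*\in\mathcal V$ by $a(w_j^*,\zeta)=a(u-v,E_j\zeta)$. The field $\zeta-\sum_jE_j\zeta$ is constant on each particle, so (2.1) gives $u-v=\sum_jw_j^*$.

If $\zeta$ is rigid on $\mathcal B_j$, then $E_j\zeta\in\mathcal V_Z$, and thus $a(w_j^*,\zeta)=F_j^{h,\rm rot}\cdot\omega_j(\zeta)$. So $w_j^*$ is the single-particle disturbance for the torque $F^h_j$ and the ambient flow $v+\sum_{i\ne j}w_i^*$.

Let $\varsigma$ be the smallest common bound for the strengths of the $w_j^*$. Lemma 4.2(2) and (4.6) give

$$
\varsigma\le C/\mathrm{De}+C\,\Gamma(Z)\,\varsigma .
$$

If $\Gamma_0$ is small, we conclude that $u=u^0+\sum_jz_j$, where $z_j$ is a dipole at $x_j$ of strength at most $C/\mathrm{De}$.

*Step 3: the velocities.* The field $u-u^0(x_i)-\sum_{j\ne i}z_j(x_i)$ is rigid on $\mathcal B_i$. By (4.6) and Sobolev's inequality, its $L^2(\mathcal B_i)$ norm is at most $C/\mathrm{De}$. Hence

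$$
\bar V_i=u^0(x_i)+\sum_{j\ne i}z_j(x_i)+O(1/\mathrm{De}).
$$

The first estimate now follows from (4.6).

For the second, let $j\ne i,k$. Join $x_i$ to $x_k$ by a path of length at most $C|x_i-x_k|$ that comes no closer to $x_j$ than its endpoints do. Then

$$
|z_j(x_i)-z_j(x_k)|\le\frac C{\mathrm{De}}|x_i-x_k|\big(|x_i-x_j|^{-3}+|x_k-x_j|^{-3}\big).
$$

Sum over $j$, and note that $|z_k(x_i)|+|z_i(x_k)|\le C/\mathrm{De}$. $\square$

## 5 Propagation of the separation

**Proposition 5.1.** *Consider (F) under (A0) and (A2), with $\Lambda$ large enough. For large $n$ there is a stopping time $\tau\le T$ with $\mathbb P(\tau<T)\le C/n$ such that, on $[0,\tau]$,*

$$
d_{\min}\ge2r\ell_n,\qquad|x_i-x_k|\ge c|x_i^0-x_k^0|,\qquad|x_i(t)-X_t(x_i^0)|\le\frac C{\log n}.
$$

*Proof.* Let $\tau_1$ be the first time at which $d_{\min}\le r\ell_n$. By a volume argument, the $k$-th nearest neighbor of any center is at distance at least $\frac13k^{1/3}d_{\min}$. Before $\tau_1$, therefore,

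$$
\Gamma(Z)\le\frac{C\log n}{\ell_n^3}\le\frac{C\,\mathrm{De}}{\sqrt{\log n}},\qquad\frac1{\mathrm{De}}\sum_{j\ne i}\frac{r^3}{|x_i-x_j|^2}\le\frac{Crn^{1/3}}{\mathrm{De}\,\ell_n^2}\le\frac C{\log n}.
$$

Also $r/\mathrm{De}\le r\ell_n\le Cn^{-1/3}$, and $r\ell_n\le|x_i-x_k|$. For large $n$, Lemma 4.5 then gives

$$
|\bar V_i-u^0(x_i)|\le C/\log n,\qquad|\bar V_i-\bar V_k|\le C_0|x_i-x_k|,\tag{5.1}
$$

where $C_0$ does not depend on $\Lambda$.

Let $\mathcal M_i$ be the martingale part of $x_i$, stopped at $\tau_1$. By (4.5), the quadratic variation of each of its components grows at rate at most $Cr^2/\mathrm{De}$. The exponential martingale inequality and a union bound yield a constant $C_1$, independent of $\Lambda$, with

$$
\mathbb P\Big(\max_i\sup_{t\le T}|\mathcal M_i|\ge C_1r\ell_n\Big)\le C/n .
$$

Let $\tau$ be the minimum of $T$, $\tau_1$ and the first time at which $\max_i|\mathcal M_i|$ reaches $C_1r\ell_n$.

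Put $L=2C_1r\ell_n$ and $y=x_i-x_k-(\mathcal M_i-\mathcal M_k)$. On $[0,\tau]$, (5.1) gives $|\dot y|\le C_0(|y|+L)$. Hence $|y(t)|+L\ge e^{-C_0T}|y(0)|$, and

$$
|x_i(t)-x_k(t)|\ge e^{-C_0T}|x_i^0-x_k^0|-2L .
$$

For $\Lambda=(8C_1+4)e^{C_0T}$, the right-hand side is at least $\frac12e^{-C_0T}|x_i^0-x_k^0|\ge2r\ell_n$. In particular $\tau<\tau_1$, which gives the bound on $\mathbb P(\tau<T)$.

The last estimate of the proposition follows from the first bound in (5.1) and Gronwall's lemma. $\square$

## 6 Passage to the limit

We treat the three models together.

* In (D) and (R), put $\tau=T$ and $\eta_n=\varepsilon(Z)+r^{s-1/2}$.
* In (F), stop all processes at the time $\tau$ of Proposition 5.1, and put $\eta_n=(\log n)^{-1/4}+r^{s-1/2}+|\mathrm{De}-\mathrm{De}_*|$.

In each case $\eta_n\to0$. On $[0,\tau]$ the particles stay in a fixed compact set, and Proposition 4.1 applies with $\eta\le C\eta_n$.

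### 6.1 The fluid velocity

For traceless $A$, define

$$
\mathfrak s(t,x,\xi):A=\mathrm{De}_*\,A:\mathbb C(\xi)\nabla u^0+3\gamma\beta\,\xi\cdot A\xi-\gamma\,h\cdot J(\xi)A ,
$$

omitting the last term in (D). For a family of measures $\nu(t)$ on $\mathbb R^3\times\mathbb S^2$, put

$$
\langle\mathcal G[\nu](t),\psi\rangle=-\int\mathfrak s:\nabla v_\psi\,d\nu(t).
$$

The solution of (3.2) is then $u=\mathcal G[f]$.

**Proposition 6.1.** *On $[0,\tau]$ we have $\frac{\mathrm{De}}{\phi_n}U_n(t)=\int_0^t\mathcal D_n\,dt'+N_n(t)$, with*

$$
\|\mathcal D_n(t)-\mathcal G[S_n](t)\|_{H^{-s}(\mathbb R^3)}\le C\eta_n .
$$

*In (D) and (R),*

$$
\mathbb E\|\partial_tN_n\|^2_{\mathcal X(\mathbb R^3)}\le C\,\mathrm{De}/n .
$$

*In (F), for every ball $\mathcal O$,*

$$
\mathbb E\|\partial_tN_n\|_{\mathcal X(\mathcal O)}^2\le C_{\mathcal O}\,\mathrm{De}/(n\phi_n).
$$

*Proof.* In (F) and (R), apply (2.5) to (3.1) with $\theta=M^{-1}b[v_\psi]$. This gives

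$$
\langle\mathcal D_n,\psi\rangle=\frac{\mathrm{De}}na(P_Zu^0-u^0,v_\psi)+\frac{\mathrm{De}}nF^h\cdot b[v_\psi]+\frac\gamma n\operatorname{div}b[v_\psi],\tag{6.1}
$$

$$
\frac d{dt}\big[\langle N_n,\psi\rangle\big]=\frac{2\gamma\,\mathrm{De}}{n^2}\,b[v_\psi]\cdot M^{-1}b[v_\psi].\tag{6.2}
$$

In (D), the Itô correction for particle $i$ is

$$
\sqrt{\kappa/\mathrm{De}}\ \mathcal R\cdot(m^{-1/2}b_i^{\rm rot})=\kappa\,\mathcal R\cdot b_i^{\rm rot}.
$$

Here we used (2.3) and the fact that $m^{-1/2}-\sqrt\gamma\,\mathrm{Id}$ is a multiple of $\xi\otimes\xi$. So (6.1) holds with only its last term, and (6.2) holds with $M$ replaced by the block-diagonal matrix with blocks $m(\xi_i)$.

Estimate the three terms in (6.1) by (4.4), (4.2) and (4.3), respectively, using $(\xi\times h)\cdot\Omega(\xi)A=h\cdot J(\xi)A$. With (4.1), this proves the bound on $\mathcal D_n$.

For the martingale, let $(\psi_l)$ be an orthonormal basis of $H_0^s(\mathcal O)$ consisting of test functions. We bound the sum over $l$ of (6.2).

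In (D) and (R), take $\mathcal O=\mathbb R^3$. By (4.1), $\sum_l|\nabla v_{\psi_l}(x)|^2\le C$ for every $x$. By (4.5), the sum is therefore at most $C\,\mathrm{De}/n$.

In (F), (2.2) gives $b[v_\psi]\cdot M^{-1}b[v_\psi]\le a(v_\psi,v_\psi)$. Let $\zeta$ be a cutoff equal to one on $\mathcal O$. Then

$$
\sum_l|\hat\psi_l(k)|^2\le C\|\zeta e^{-ik\cdot x}\|_{H^{-s}}^2\le C(1+|k|)^{-2s}.
$$

Since $s>\frac12$, it follows that

$$
\sum_la(v_{\psi_l},v_{\psi_l})\le\frac C{r^3}\int_{\mathbb R^3}\frac{dk}{|k|^2(1+|k|)^{2s}}\le\frac C{r^3}.
$$

The sum is thus at most $C\,\mathrm{De}/(n^2r^3)=C\,\mathrm{De}/(n\phi_n)$.

Let $\vartheta_n$ denote the bound just obtained. Then $N_n$ is an $H^{-s}(\mathcal O)$-valued martingale with $\mathbb E\|N_n(t)-N_n(t')\|^2\le\vartheta_n|t-t'|$. As $1-s<\frac12$, we get $\mathbb E\|N_n\|^2_{H^{1-s}(0,T;H^{-s})}\le C\vartheta_n$. Finally, $\partial_t$ maps $H^{1-s}$ boundedly into $H^{-s}$. $\square$

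### 6.2 The empirical measure

We label the particles by their initial positions and set $\hat S_n(t)=\frac1n\sum_i\delta_{(x_i^0,\xi_i(t))}$. Define

$$
\mathcal L=\Delta_\xi+\big(\mathrm{De}_*J(\xi)\nabla u^0+P_{\xi^\perp}h\big)\big(t,X_t(x),\xi\big)\cdot\nabla_\xi .
$$

**Lemma 6.2.** *For smooth $\varphi(t,x,\xi)$, on $[0,\tau]$,*

$$
\mathrm{De}\;d\langle\hat S_n,\varphi\rangle=\Big(\langle\hat S_n,\mathrm{De}\,\partial_t\varphi+\mathcal L\varphi\rangle+O(\eta_n)\Big)dt+d\mathcal N,
$$

*where $\mathcal N$ is a martingale with $\frac d{dt}[\mathcal N]\le C\,\mathrm{De}/n$. The constants depend on $\varphi$.*

*Proof.* In (D) this is Itô's formula. In (F) and (R), let $G$ be the torque vector with $G_i^{\rm rot}=\mathcal R\varphi(t,x_i^0,\xi_i)$. Then

$$
d\langle\hat S_n,\varphi\rangle=\langle\hat S_n,\partial_t\varphi\rangle\,dt+\tfrac1nG\cdot\circ\,dY .
$$

By (2.5), the drift of $\frac{\mathrm{De}}nG\cdot\circ\,dY$ is

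$$
\frac1nG\cdot\Pi u_Z[\mathrm{De}\,u^0,\mathrm{De}\,F^h]+\frac\gamma n\operatorname{div}\Pi u_Z[0,G]+\frac\gamma n\sum_i\sum_{k,l}(M_{ii}^{\rm rot})_{kl}\,\mathcal R_k\mathcal R_l\varphi(t,x_i^0,\xi_i),
$$

where $G$ is held fixed in the middle term.

By (4.2) and Proposition 5.1, the first term equals $\langle\hat S_n,(\mathcal L-\Delta_\xi)\varphi\rangle+O(\eta_n)$. The second is $O(\eta_n)$, by (4.3) with $v=0$. By (4.2) and (2.3), the third equals $\langle\hat S_n,\Delta_\xi\varphi\rangle+O(\eta_n)$.

Finally, $\frac d{dt}[\mathcal N]=2\gamma\,\mathrm{De}\,n^{-2}\,G\cdot MG\le C\,\mathrm{De}/n$ by (4.5). $\square$

Let $\hat f(t)$ be the pull-back of $f(t)$ under $(x,\xi)\mapsto(X_t(x),\xi)$. By Proposition 5.1, it suffices to prove that $\hat S_n$ converges to $\hat f$. All limits below are in probability.

**Deborah number one.** Fix $t$ and a smooth function $\varphi^t$. Solve $\partial_{t'}\varphi+\mathcal L\varphi=0$ on $[0,t]$ with $\varphi(t)=\varphi^t$. This is a backward parabolic equation on the sphere with smooth parameter $x$, so $\varphi$ is smooth. Lemma 6.2 and (A0) give

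$$
\langle\hat S_n(t),\varphi^t\rangle\to\langle f_0,\varphi(0)\rangle=\langle\hat f(t),\varphi^t\rangle .
$$

For time-independent $\varphi$, Lemma 6.2 and Doob's inequality show that $t\mapsto\langle\hat S_n(t),\varphi\rangle$ is Lipschitz uniformly in $n$, up to a term that tends to zero uniformly in $t$. The convergence is therefore uniform in $t$.

All the measures are supported in one compact set. On this set, finitely many smooth functions approximate all $1$-Lipschitz functions, modulo constants, to any given accuracy. Hence $\sup_t\mathcal W_1(\hat S_n,\hat f)\to0$.

**Small Deborah numbers.** Let $\varphi$ be smooth, and put $\bar\varphi(t,x)=\int\varphi\,\bar f_{t,X_t(x)}\,d\xi$. By the Fredholm alternative on the sphere, the equation $\mathcal L\tilde\varphi=\varphi-\bar\varphi$ has a unique solution with mean zero in $\xi$. Both $\bar f$ and $\tilde\varphi$ depend smoothly on $(t,x)$; see [HLM, Appendix A], where the same corrector is used. Lemma 6.2, applied to $\tilde\varphi$, gives

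$$
\mathbb E\Big|\int_0^\tau\langle\hat S_n,\varphi-\bar\varphi\rangle\,dt\Big|\le C\big(\mathrm{De}+\eta_n+\sqrt{\mathrm{De}/n}\big)\to0 .
$$

Since $\bar\varphi$ does not depend on $\xi$,

$$
\langle\hat S_n(t),\bar\varphi(t)\rangle=\langle S_n(0),\bar\varphi(t)\rangle\to\int\bar\varphi(t)\,d\rho_0=\langle\hat f(t),\varphi(t)\rangle .
$$

The claim for continuous $\varphi$ follows by density.

### 6.3 Proof of Theorems 3.1 and 3.2

Proposition 5.1 gives Theorem 3.2(1), and Section 6.2 gives the convergence of $S_n$ in all cases. On $\{\tau=T\}$,

$$
\frac{\mathrm{De}}{\phi_n}(u_n-u^0)-u=\partial_tN_n+\big(\mathcal D_n-\mathcal G[S_n]\big)+\mathcal G[S_n-f].
$$

Proposition 6.1 controls the first two terms on the right.

For the third, let $\Psi$ range over the unit ball of $H_0^s(0,T;H^s(\mathbb R^3))$. By (4.1) and the embedding of $H^s(0,T)$ into $C^{0,s-1/2}$, the functions $\mathfrak s:\nabla v_{\Psi(t)}(x)$ are bounded and equicontinuous on compact sets of $(t,x,\xi)$. By the Arzelà–Ascoli theorem, the convergence of $S_n$ is uniform over this family. Hence $\mathcal G[S_n-f]\to0$ in probability in $\mathcal X(\mathbb R^3)$. $\square$

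### 6.4 Proof of Theorem 3.3

Sufficiency is Theorem 3.2(4). For necessity, pass to a subsequence along which $n\phi_n$ is bounded.

Choose a divergence-free $v\in C_c^\infty(\mathbb R^3)$ equal to $e_1$ on an open ball that contains the support of $f$ and all particles up to time $\tau$. Let $\psi=-\Delta v$, so that $v_\psi=v$, and let $\mathcal O$ contain its support.

Then $\langle u,\psi\rangle=0$. Moreover, $v\in\mathcal V_Z$, and $b[v]$ is a constant translation. All three terms in (6.1) therefore vanish. By (6.2) and (2.2),

$$
\frac d{dt}\big[\langle N_n,\psi\rangle\big]=\frac{2\gamma}{n\phi_n}\operatorname{Cap}(Z),\qquad\operatorname{Cap}(Z)=\min\Big\{\int|\nabla w|^2:\ w\in\mathcal V,\ w=e_1\text{ on }\bigcup_i\mathcal B_i\Big\}.
$$

Taking for $w$ either $v$ or a sum of local extensions of $e_1$ shows that $\operatorname{Cap}\le C\min(1,nr)$.

Conversely, let $\nu$ be the normalized Lebesgue measure on $\bigcup_i\mathcal B_i$. Every admissible $w$ satisfies $1=\int w\cdot e_1\,d\nu\le\|\nabla w\|_{L^2}\|\nu\|_{\dot H^{-1}}$. By Proposition 5.1, $d_{\min}\ge cn^{-1/3}$ on $[0,\tau]$, so that

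$$
\|\nu\|_{\dot H^{-1}}^2\le\frac C{nr}+\frac C{n^2}\sum_{i\ne j}\frac1{|x_i-x_j|}\le C\Big(1+\frac1{nr}\Big).
$$

On $[0,\tau]$, the rate of the quadratic variation thus lies between $cq_n$ and $Cq_n$, where

$$
q_n=\min\Big(\frac1{n\phi_n},\frac1{nr^2}\Big).
$$

Since $nr^2=(n\phi_n)^{2/3}n^{-1/3}$, the sequence $q_n$ is bounded below by a positive constant.

Fix a nonzero $\zeta\in C_c^\infty(0,T)$, and let $W_n=\int_0^\tau\zeta\,d\langle N_n,\psi\rangle$. For large $n$ we have $\mathbb EW_n^2\ge cq_n$. The Burkholder–Davis–Gundy inequality gives $\mathbb EW_n^4\le Cq_n^2$. By the Paley–Zygmund inequality, $\mathbb P(|W_n|\ge c')\ge c'$ for some $c'>0$.

On $\{\tau=T\}$, $W_n$ is the pairing of $\phi_n^{-1}(u_n-u^0)-u$ with $\zeta\otimes\psi$. Since $\mathbb P(\tau=T)\to1$, (3.3) fails. $\square$
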